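\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{rema}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\def\R{{\mathbb{R}}}
\def\F{{\mathcal{F}}}
\def\B{{\mathcal{B}}}
\def\G{{\mathcal{G}}}
\def\one{{\mathbf{1}}}
\def\dd{\,\mathrm{d}}
\def\eps{\varepsilon}
\newcommand{\step}[1]{\vskip 4mm\noindent\underline{\bf #1}\par\smallskip}

\title{Sign changes and zeros of random multiplicative walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We study the number $V(x)$ of sign changes up to $x$ of the partial sums of a random multiplicative function with Rademacher values at the primes. We show that $V(x)=x^{1/2+o(1)}$ almost surely, both in the squarefree and in the completely multiplicative model. In the squarefree model we also find the exact order of the mean, $\E V(x)\asymp\sqrt x\,(\log\log x)^{1/4}$. In particular, on average this walk changes sign more often than the simple random walk.
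\end{abstract}

\section{Introduction}
Let $X_2,X_3,X_5,\dots$ be independent Rademacher (that is, uniform on $\{-1,+1\}$) random variables indexed by the primes, and let $\F_y=\sigma(X_p:\ p\le y)$. There are two standard ways to extend them to a multiplicative function:
$$
\text{(I)}\quad f(n)=\mu^2(n)\prod_{p\mid n}X_p,
\qquad\qquad
\text{(II)}\quad f(n)=\prod_{p^k\Vert n}X_p^k .
$$
Model (I), supported on the squarefree integers, is Wintner's~\cite{WIN} model of the M\"obius function. Model (II) imitates the Liouville function and real characters. In both cases we consider the walk
$$
S(x)=\sum_{n\le x}f(n).
$$

\begin{defn}
Let $Z(x)$ be the number of positive integers $n\le x$ with $S(n)=0$. Let $V(x)$ be the number of sign changes in the sequence $S(1),\dots,S(\lfloor x\rfloor)$ after its zero terms are deleted. Clearly $V(x)\le Z(x)$.
\end{defn}

The problem is to find how fast $V(x)$ grows. That $V(x)\to\infty$ a.s.\ was shown by Aymone, Heap and Zhao~\cite{AHZ} for (I), and by Aymone~\cite{AY2} for (II). In model (I), Geis and Hiary~\cite{GH} proved that $V(x)\gg(\log\log\log x)^{1/2-\eps}$ a.s., and Klurman, Lamzouri and Munsch~\cite{KLM} improved this to $\log\log x/\log\log\log\log x$. Recently Gou and Xu~\cite{GX} deduced further almost sure lower bounds, including the first ones for (II), from estimates of large fluctuations.

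For the mean in model (I), Aymone~\cite{AY3} proved that $\E V(x)\gg(\log x)(\log\log x)^{-1/2-\eps}$. He speculated that the truth is similar to the order $\sqrt x$ of the simple random walk. All these arguments find sign changes one at a time, along a sparse sequence of scales. To our knowledge, no lower bound of the form $x^c$ with $c>0$ was known in either model, even for the mean.

We show that $V(x)=x^{1/2+o(1)}$ a.s.\ in both models (Theorem~\ref{th:as}), and that in model (I) the mean has order $\sqrt x(\log\log x)^{1/4}$ (Theorem~\ref{th:mean}). Thus the exponent suggested in~\cite{AY3} is correct, but the mean exceeds $\sqrt x$ by an unbounded factor.

Our method comes from the work of Bhattacharya and Volkov~\cite{BV} on the recurrence of $a_1X_1+\dots+a_nX_n$ with non-random weights. They cut the walk at a sequence of scales, keep the contribution of the past small, and reserve a block of equal steps to remove the arithmetic obstruction to an exact return. The small conditional probabilities of a return are then accumulated outside some exceptional events. Here the weighted Rademacher sum appears after conditioning on the small primes, as in Harper~\cite{HAR}, and the primes in $(n/2,n]$ supply the block of equal steps. The main new difficulty is that the past keeps moving, since the small primes affect $f(n)$ for ever. We shall show that its contribution is nevertheless small on a set of times which is spread out enough for a second moment argument.

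We first collect some general facts. Unless a model is specified, statements hold for both. The letter $p$ always denotes a prime, $\Vert\cdot\Vert_q$ is the norm in $L^q(\P)$, and $\ll$, $\gg$, $\asymp$ have their usual meaning, with non-random constants. By the prime number theorem in short intervals (see e.g.~\cite{HUX}), for large $w$
\begin{align}\label{eq:short}
\pi(w+w')-\pi(w)\asymp \frac{w'}{\log w},\qquad w^{2/3}\le w'\le w.
\end{align}

List the support of $f$, which is non-random, as $1=n_1<n_2<\dots$. For $n=n_i$ write $n^+=n_{i+1}$, and call $n$ {\em admissible} if $i$ is even. For admissible $n$ the number $S(n)$ is even whatever the signs are. The pairs $\{n,n^+\}$ with $n$ admissible partition $\{n_2,n_3,\dots\}$, and $n^+\le n+n^{2/3}$ for large $n$ by~\eqref{eq:short}. Since the non-zero steps of $S$ equal $\pm1$,
\begin{align}\label{eq:V}
V(x)=\sum_{n\text{ admissible},\ n^+\le x}\one_{C_n},
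\qquad C_n=\{S(n)=0,\ f(n)=f(n^+)\}.
\end{align}

Let $S_y(x)$ be the sum of $f(n)$ over those $n\le x$ whose prime factors are all at most $y$. If $x\le y^2$, then
\begin{align}\label{eq:split}
S(x)=S_y(x)+\sum_{y<p\le x}S(x/p)\,X_p .
\end{align}
The integer weights $S(x/p)$ are $\F_y$-measurable, so $S_y(x)=\E(S(x)\mid\F_y)$. Define
$$
v(x,y)^2=\sum_{y<p\le x}S(x/p)^2,\qquad
h(u)=e^{-u/2}S(e^u),\qquad Q(T)=\int_0^Th(u)^2\dd u .
$$

\begin{lemma}\label{lem:var}
Let $n$ be large, $n^{9/10}\le y\le n/2$ and $\rho=\log(n/y)$. Then
$$
\frac{n}{\log n}\,Q(\rho/2)\ll v(n,y)^2\ll\frac n{\log n}\,Q(2\rho).
$$
\end{lemma}
\begin{proof}
Put $K=\lfloor n/y\rfloor\ge2$. By~\eqref{eq:short}, for $1\le k\le K$ the number of primes with $\lfloor n/p\rfloor=k$ is $\asymp n/(k(k+1)\log n)$. The interval $(y,n]$ contains all the primes with $k\le K-1$, and none with $k>K$. It remains to note that
$$
\sum_{k\le K-1}\frac{S(k)^2}{k(k+1)}=Q(\log K)
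$$
for every integer $K\ge2$, and that $\rho/2\le\log K<\log(K+1)\le2\rho$.
\end{proof}

We will use Harper's theorem~\cite[Theorem 2]{HAR} that in model (I)
\begin{align}\label{eq:harper}
\E|S(x)|\asymp\frac{\sqrt x}{(\log\log x)^{1/4}} .
\end{align}
By~\eqref{eq:split} and the inequalities of Jensen and Khintchine, for $x\le y^2$,
\begin{align}\label{eq:khin}
\E|S_y(x)|\le\E|S(x)|,\qquad \E\, v(x,y)\ll\E|S(x)-S_y(x)|\le2\,\E|S(x)|.
\end{align}
The next lemma is proved in Appendix~2.

\begin{lemma}\label{lem:Q}
(a) Almost surely, $Q(T)=T^{1+o(1)}$ as $T\to\infty$.

\noindent (b) In model (I), $\E\,Q(T)^{-1/2}\ll T^{-1/2}(\log T)^{1/4}$ for large $T$.
\end{lemma}

\section{Returns to zero at a fixed time}
A long block of unit weights leaves parity as the only arithmetic obstruction. We prove this by a standard splitting of the Fourier integral; compare with~\cite[Appendix 2]{BV}.

\begin{lemma}\label{lem:LLT}
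Let $a_1,\dots,a_r$ be integers with $|a_i|\le B$, at least $N\ge1$ of which are equal to $1$, and let $v^2=\sum a_i^2$. If $Y_1,\dots,Y_r$ are independent Rademacher variables and $z\equiv\sum a_i\pmod 2$, then
$$
\P\Big(\sum a_iY_i=z\Big)=\sqrt{\frac2\pi}\,\frac{e^{-z^2/(2v^2)}}{v}
+O\left(\frac{B^2}{v^3}+e^{-N/(2B^2)}\right).
$$
\end{lemma}
\begin{proof}
The parity assumption makes the Fourier integrand $\pi$-periodic, so the probability equals
$$
\frac1\pi\int_{-\pi/2}^{\pi/2}\cos(tz)\prod_i\cos(a_it)\dd t .
$$
The main term equals $\frac1\pi\int_\R\cos(tz)e^{-v^2t^2/2}\dd t$. Since $0\le\cos t\le e^{-t^2/2}$ for $|t|\le\pi/2$ and $v^2\ge N$, the range $|t|>1/B$ contributes $O(e^{-N/(2B^2)})$ to both integrals. For $|w|\le1$ we have $0\le-\log\cos w-w^2/2\le w^4$. Hence for $|t|\le1/B$ the integrands differ by at most $B^2v^2t^4e^{-v^2t^2/2}$, whose integral is $O(B^2/v^3)$.
\end{proof}

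\begin{prop}\label{prop:one}
Fix $K\ge1$. Let $n$ be a sufficiently large integer, $n^{9/10}\le y\le n/2$ and $v=v(n,y)$.

\noindent (a) We have $\P(S(n)=0\mid\F_y)\ll1/v$.

\noindent (b) If $n$ is admissible and $nn^+$ has a prime factor larger than $y$, then
$$
\P(C_n\mid\F_y)\gg_K 1/v\qquad\text{on the event }\{|S_y(n)|\le Kv\}.
$$
\end{prop}
\begin{proof}
Given $\F_y$, apply Lemma~\ref{lem:LLT} to the sum in~\eqref{eq:split}, with $B=n^{1/10}$ and $N=\pi(n)-\pi(n/2)\gg n/\log n$. Since $N\le v^2\le n^2$, the error term is $o(1/v)$ uniformly. If the parity is wrong, the probability is zero. This gives (a).

For (b), note that $n^+<y^2$ and $n^+-n<y$. So one or two primes $p>y$ divide $nn^+$, each exactly once. Reveal their signs as well. This determines $f(n)f(n^+)$, which equals $1$ with conditional probability $1/2$. It removes at most two terms from the sum in~\eqref{eq:split}, so it changes the known part of $S(n)$ by at most $2B=o(v)$, and the variance by at most $2B^2=o(v^2)$. The parity condition holds because $S(n)$ is always even. Now apply Lemma~\ref{lem:LLT} to the remaining terms.
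\end{proof}

\section{Mean number of sign changes}
\begin{thm}\label{th:mean}
In model (I), for large $x$,
$$
\E V(x)\asymp\E Z(x)\asymp\sqrt x\,(\log\log x)^{1/4}.
$$
\end{thm}
\begin{proof}
Put $y=x^{9/10}$ and $s=\sqrt x(\log\log x)^{-1/4}$, and let $x/2<n\le x$. By Lemmas~\ref{lem:var} and~\ref{lem:Q}(b),
\begin{align}\label{eq:inv}
\E\,v(n,y)^{-1}\ll1/s .
\end{align}
Proposition~\ref{prop:one}(a) now gives $\P(S(n)=0)\ll1/s\asymp(\log\log n)^{1/4}/\sqrt n$. Summation over $n$ yields the upper bound for $\E Z(x)$.

For the lower bound, consider the integers $kp\in(x/2,x]$ with $k\le x^{1/10}/2$ squarefree. They are distinct and squarefree, they have $p>y$, and their number is
$$
\gg\sum_{k\le x^{1/10}/2}\frac{\mu^2(k)\,x}{k\log x}\gg x .
$$
Each of them belongs to a pair $\{n,n^+\}$ with $n$ admissible. So there are $\gg x$ admissible $n$ such that $x/2<n<n^+\le x$ and $nn^+$ has a prime factor larger than $y$.

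Fix such an $n$. By~\eqref{eq:harper}, \eqref{eq:khin}, \eqref{eq:inv} and Markov's inequality, there is an absolute constant $K$ such that, with probability at least $1/2$,
$$
|S_y(n)|\le Ks\qquad\text{and}\qquad s/K\le v(n,y)\le Ks .
$$
Proposition~\ref{prop:one}(b), with $K^2$ in place of $K$, gives $\P(C_n)\gg1/s$. Hence $\E V(x)\gg x/s$ by~\eqref{eq:V}.
\end{proof}

\begin{rema}
The extra factor is the reciprocal of Harper's saving in~\eqref{eq:harper}. The walk makes $\asymp x$ steps over fewer levels than a simple random walk, so it visits each of them more often.
\end{rema}

\section{Almost sure number of sign changes}
\begin{thm}\label{th:as}
In both models, almost surely, for all sufficiently large $x$,
$$
\sqrt x\,\exp\left(-(\log x)^{0.97}\right)\le V(x)\le Z(x)\le\sqrt x\,(\log x)^2 .
$$
\end{thm}

\begin{proof}
Proposition~\ref{prop:one}(a) with $y=n/2$ gives $\P(S(n)=0)\ll\sqrt{(\log n)/n}$, so $\E Z(2^j)\ll2^{j/2}j^{1/2}$. By Markov's inequality and the Borel--Cantelli lemma, a.s.\ $Z(2^j)\le2^{j/2}j^{7/4}$ for large $j$. The upper bound follows by monotonicity. The proof of the lower bound has five steps.

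\step{Step 1: Choice of scales}
Let $L$ be a large integer and $\eta=10^{-4}$. Put
$$
T=L^{29/30},\qquad \tau=L^{1/10},\qquad \varphi=L^{-23/30},\qquad
\theta=L^{-1/60-\eta},\qquad J=\lceil L^{3\eta}\rceil,
$$
and note that $\varphi T=\tau^2$. For $0\le j\le J$ let $u_j=L+3jT$ and $y_j=e^{u_j}$. Then $u_J=L+O(L^{0.967})$. Define
\begin{align}\label{eq:B}
\B_L&=\Big\{\sum_{p\le z}\frac{X_p}{\sqrt p}\le\eta\log L\ \text{ for all }z\le e^L\Big\},\\
\G_L&=\B_L\cap\left\{L^{-\eta}t\le Q(t)\le L^{\eta}t\ \text{ for all }t\in[1/3,L]\right\}.\nonumber
\end{align}
Both events belong to $\F_{y_0}$. Since $\sum_{p>3}1/(p(\log\log p)^2)<\infty$, Kolmogorov's strong law gives $\sum_{p\le z}X_p/\sqrt p=o(\log\log z)$ a.s. Together with Lemma~\ref{lem:Q}(a) and $Q(1/3)>0$, this shows that a.s.\ $\G_L$ occurs for all large $L$.

Suppose that $e^L\le y\le n/2$, $n\le e^{2L}$ and $\log(n/y)\le2T$. Then $y\ge n^{9/10}$, so Lemma~\ref{lem:var} and Proposition~\ref{prop:one} apply, and on $\G_L$
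\begin{align}\label{eq:vG}
L^{-\eta}\,\frac{\log(n/y)}{L}\ll\frac{v(n,y)^2}{n}\ll L^{\eta}\,\frac{\log(n/y)}L .
\end{align}

\step{Step 2: Splitting a window}
In Steps 2--4 we fix $j<J$ and write $y=y_j$. Let $N=\lfloor T/(3\tau)\rfloor$. Inside the window $[u_j+T,u_j+2T]$ consider the $N$ {\em slots}
$$
[b,b+2\tau],\qquad b=u_j+T+3i\tau,\quad 0\le i<N.
$$
Divide each slot into {\em cells} of a common length between $\varphi/2$ and $\varphi$. For a cell $I=[g,g']$, let $P_I$ be the set of admissible $n\in(e^g,e^{g'}]$ such that $n$ or $n^+$ is prime. Every prime belongs to exactly one pair $\{n,n^+\}$ with $n$ admissible, so by~\eqref{eq:short}
\begin{align}\label{eq:PI}
|P_I|\asymp\varphi e^g/L .
\end{align}
Call $I$ {\em low} if $|S_y(n)|\le\theta\sqrt n$ for at least half of the $n\in P_I$, and let
$$
D_j=\{\text{at least $N/2$ slots contain a low cell}\}\in\F_y .
$$

\step{Step 3: Estimating the contribution of the past}
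We claim that
\begin{align}\label{eq:D}
\P(\G_L\cap D_j^c)\ll L^{-1/30+4\eta}.
\end{align}
We use, as in~\cite{AY3}, that averages of $h$ over long intervals are small. This forces the past to approach zero in most slots, and a fourth moment bound keeps it there for a whole cell.

For $u$ in the window put
$$
a(u)=e^{-u/2}S_y(e^u)=\E(h(u)\mid\F_y),\qquad \bar a(u)=\frac1\tau\int_u^{u+\tau}a(w)\dd w .
$$
For a cell $I=[g,g']$ define
$$
\omega_I=|a(g')-a(g)|+\frac1{g'-g}\int_I|a(u)-a(g)|\dd u+\frac1{|P_I|}\sum_{n\in P_I}|a(\log n)-a(g)| .
$$
Call a slot $[b,b+2\tau]$ {\em biased} if $\int_b^{b+\tau}\bar a(u)^2\dd u>\tau\theta^2/64$. Call it {\em rough} if $\omega_I>\theta/8$ for one of its cells.

A slot which is neither biased nor rough contains a low cell. Indeed, suppose that $|a(g)|>\theta/2$ at the left endpoint $g$ of each of its cells. Consecutive values differ by at most $\theta/8$, so they all have the same sign. The step function with these values is within $2\tau\cdot\theta/8$ of $a$ in $L^1[b,b+2\tau]$. Thus $|\bar a|\ge\theta/4$ on $[b,b+\tau]$, and the slot is biased, a contradiction. So $|a(g)|\le\theta/2$ for some cell $I$. By the last term of $\omega_I$, at most a quarter of the $n\in P_I$ have $|a(\log n)-a(g)|>\theta/2$, and hence $I$ is low.

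Since $\B_L\in\F_y$, Jensen's inequality and Lemma~\ref{lem:avg} of Appendix~1 give
$$
\frac1N\,\E\left[\one_{\B_L}\cdot\#\{\text{biased slots}\}\right]
\ll\frac1{N\tau\theta^2}\cdot\frac{L^{1+2\eta}}\tau\asymp L^{-1/30+4\eta}.
$$
Conditional expectation is a contraction in $L^2$ and in $L^4$. So by Lemma~\ref{lem:inc} of Appendix~1 and Minkowski's inequality, $\omega_I\le\omega'+\omega''$, where $\Vert\omega'\Vert_4\ll\varphi\sqrt L\log L$ and $\Vert\omega''\Vert_2\ll\varphi$. A given slot is therefore rough with probability
$$
\ll\frac\tau\varphi\left(\frac{\varphi^4L^2\log^4L}{\theta^4}+\frac{\varphi^2}{\theta^2}\right)
=L^{-4/30+4\eta}\log^4L+L^{-19/30+2\eta}\ll L^{-1/30}.
$$
On $D_j^c$ more than half of the slots are biased or rough, so Markov's inequality yields~\eqref{eq:D}.

\step{Step 4: Estimating the number of crossings}
Let $A_j=\{V(y_{j+1})\ge e^{L/2}/L\}\in\F_{y_{j+1}}$. We claim that, for an absolute constant $c>0$,
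\begin{align}\label{eq:A}
\P(A_j\mid\F_{y})\ge cL^{-2\eta}\qquad\text{on }\G_L\cap D_j .
\end{align}
Fix the signs of the primes up to $y$ so that $\G_L\cap D_j$ occurs, and write $\P'$, $\E'$ for the conditional probability and expectation. In each slot which has a low cell, select the first such cell $I$. Let $P$ consist of those elements $n$ of the selected sets $P_I$ for which $|S_y(n)|\le\theta\sqrt n$. Put
$$
Y=\sum_{n\in P}\frac{\one_{C_n}}{\sqrt n},\qquad
m=\frac\varphi\tau\sqrt{\frac TL}=\sqrt{\frac\varphi L}=L^{-53/60}.
$$
By~\eqref{eq:PI}, each selected cell contributes $\asymp\varphi/L$ to $\sum_{n\in P}1/n$, and there are $\asymp T/\tau$ such cells. For $n\in P$ we have $T\le\log(n/y)\le 2T$, so~\eqref{eq:vG} gives $v(n,y)\ge\theta\sqrt n\ge|S_y(n)|$. By Proposition~\ref{prop:one} with $K=1$ and~\eqref{eq:vG},
$$
L^{-\eta/2}\sqrt{\frac L{Tn}}\ll\P'(C_n)\le\P'(S(n)=0)\ll L^{\eta/2}\sqrt{\frac L{Tn}}.
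$$
Consequently,
\begin{align}\label{eq:first}
\E'Y\gg L^{-\eta/2}m,\qquad \sum_{n\in P}\frac{\P'(S(n)=0)}{\sqrt n}\ll L^{\eta/2}m .
\end{align}

Next we show that for every $n\in P$
\begin{align}\label{eq:green}
\sum_{n'\in P,\ n'\ge n}\frac{\P(S(n')=0\mid\F_n)}{\sqrt{n'}}\ll L^{\eta/2}m .
\end{align}
Let $n\in P_I$. If $n'$ is the $k$-th element of $P_I$ after $n$, then $(n,n']$ contains at least $k-1$ primes. As $n'<2n$, each of them has weight $1$ in the decomposition~\eqref{eq:split} of $S(n')$ given $\F_n$. Thus $\P(S(n')=0\mid\F_n)\ll k^{-1/2}$. So the cell $I$, including the term $n'=n$, contributes
$$
\ll\sqrt{|P_I|/n}\ll\sqrt{\varphi/L}=m .
$$
If $n'$ lies $k\ge1$ slots after $n$, then $k\tau\le\log(n'/n)\le T$. By Proposition~\ref{prop:one}(a) and~\eqref{eq:vG}, applied to the pair $(n',n)$, all the later slots together contribute
$$
\ll L^{\eta/2}\sum_{k\le N}\frac\varphi L\sqrt{\frac L{k\tau}}\ll L^{\eta/2}m .
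$$
This proves~\eqref{eq:green}.

Since $C_n\subseteq\{S(n)=0\}\in\F_n$, it follows from~\eqref{eq:first} and~\eqref{eq:green} that $\E'Y^2\ll L^\eta m^2$. By the Paley--Zygmund inequality, $\P'(Y\ge\E'Y/2)\gg L^{-2\eta}$. Moreover, $\E'Y/2\ge1/L$ for large $L$. All $n\in P$ satisfy $e^L\le n<n^+\le y_{j+1}$, so $V(y_{j+1})\ge e^{L/2}Y$ by~\eqref{eq:V}. Hence~\eqref{eq:A} holds.

\step{Step 5: Combining the windows}
We now argue as in the modified conditional Borel--Cantelli lemma of~\cite[Appendix 1]{BV}. If $V(y_J)<e^{L/2}/L$, then none of $A_0,\dots,A_{J-1}$ occurs. By~\eqref{eq:D}, \eqref{eq:A} and successive conditioning on $\F_{y_{J-1}},\dots,\F_{y_0}$,
\begin{align*}
\P\left(\G_L,\ V(y_J)<\frac{e^{L/2}}L\right)
&\le\sum_{j<J}\P(\G_L\cap D_j^c)+\P\Big(\bigcap_{j<J}(\G_L\cap D_j\cap A_j^c)\Big)\\
&\ll L^{-1/30+7\eta}+(1-cL^{-2\eta})^J\ll L^{-1/31}.
\end{align*}
This is summable along $L_k=k^{32}$. Hence a.s.\ $V(y_J)\ge e^{L/2}/L$ for $L=L_k$ and all large $k$.

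Given a large $x$, take the largest $L=L_k$ for which $y_J\le x$. Since $L_{k+1}-L_k\ll L_k^{31/32}$ and $u_J=L+O(L^{0.967})$, we have $\log x-L\ll(\log x)^{31/32}$. As $31/32<0.97$, the bound $V(x)\ge e^{L/2}/L$ proves the theorem.
\end{proof}

Sign changes of short quadratic character sums were studied in~\cite{KLM}. For the Legendre symbol and sums of logarithmic length, we obtain the exact exponent.

\begin{corollary}
Let $R\to\infty$ and $x=x(R)\to\infty$, with $x\le\frac13\log R$. Then for all but $o(\pi(R))$ primes $q\le R$, the sums $\sum_{n\le w}\big(\frac nq\big)$, $w\le x$, change sign $x^{1/2+o(1)}$ times.
\end{corollary}
\begin{proof}
By quadratic reciprocity, for $q>x$ the vector $\big(\big(\frac pq\big)\big)_{p\le x}$ depends only on $q$ modulo $4\prod_{p\le x}p$, and each vector corresponds to a proportion $2^{-\pi(x)}$ of the reduced classes. The modulus is at most $\sqrt R$ for large $R$. By the Brun--Titchmarsh inequality, each vector occurs for $O(2^{-\pi(x)}\pi(R))$ primes $q\le R$. By Theorem~\ref{th:as} for model (II), only $o(2^{\pi(x)})$ vectors violate the bounds stated there.
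\end{proof}

\begin{rema}
We have not optimized the exponent $0.97$. In model (I), Theorem~\ref{th:mean} shows that $V(x)/(\sqrt x(\log\log x)^{1/4})$ is tight. We do not prove that it is bounded away from zero in probability.
\end{rema}

\section*{Appendix 1: Increments and averages of the walk}
The fourth moment count in the next proof is a form of an estimate of Chatterjee and Soundararajan~\cite{CS}.

\begin{lemma}\label{lem:inc}
Let $L$ be a large integer and $1/L\le\varphi\le1/2$. One can write $h=h'+h''$ so that, whenever $L\le u\le2L$ and $u\le u_1\le u+\varphi$,
$$
\Vert h'(u_1)-h'(u)\Vert_4\ll\varphi\sqrt L\log L,\qquad \Vert h''(u_1)-h''(u)\Vert_2\ll\varphi .
$$
\end{lemma}
\begin{proof}
\underline{Model (I)}. Let $w\ge2$ and $w^{-1/3}\le\delta\le1$. We first show that
\begin{align}\label{eq:four}
\E(S(w')-S(w))^4\ll\delta^2w^2(1+\delta\log w)^2,\qquad w\le w'\le(1+\delta)w .
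\end{align}
The left side is at most the number of quadruples of squarefree $m_1,\dots,m_4\in(w,(1+\delta)w]$ whose product is a square. In such a quadruple each prime divides an even number of the $m_i$. Therefore
$$
m_1=abc,\qquad m_2=ab'c',\qquad m_3=a'bc',\qquad m_4=a'b'c
$$
for some positive integers; the primes dividing all four numbers go into both $a$ and $a'$. Since $(a/a')^2=m_1m_2/(m_3m_4)$, there are at most $1+2\delta a$ choices of $a'$ given $a$, and similarly for $b'$ and $c'$. So the number of quadruples is at most
$$
\sum_{w<abc\le(1+\delta)w}(1+2\delta a)(1+2\delta b)(1+2\delta c).
$$
By symmetry we may assume that $a\ge b,c$. Then $bc\le(2w)^{2/3}\ll\delta w$, so both $1+2\delta a$ and the number of choices of $a$ are $O(\delta w/(bc))$. The sum is thus $\ll\delta^2w^2\big(\sum_{b\le2w}(1+2\delta b)/b^2\big)^2$, which gives~\eqref{eq:four}.

Summing over dyadic intervals with $\delta=1$, we also get $\Vert S(w)\Vert_4\ll\sqrt{w\log w}$. Now
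$$
h(u_1)-h(u)=e^{-u_1/2}\big(S(e^{u_1})-S(e^u)\big)+\big(e^{(u-u_1)/2}-1\big)h(u).
$$
By~\eqref{eq:four} with $\delta=2\varphi$, this has $L^4$ norm $O(\varphi\sqrt L)$, even for $L/2\le u\le2L$. We take $h''=0$.

\vskip 2mm\noindent
\underline{Model (II)}. Let $f_{\rm I}$ and $h_{\rm I}$ refer to model (I) with the same signs. Write $n=rd^2$ with $r$ squarefree, so that $f(n)=f_{\rm I}(r)$. Separating $d\le L$ from $d>L$, we get $h=h'+h''$, where
$$
h'(u)=\sum_{d\le L}\frac{h_{\rm I}(u-2\log d)}d,\qquad
h''(u)=\sum_rf_{\rm I}(r)c_r(u),
$$
and $c_r(u)=e^{-u/2}\big(\lfloor\sqrt{e^u/r}\rfloor-L\big)_+$. The bound for $h'$ follows from the previous case. The coefficient $c_r(u)$ is within $e^{-u/2}$ of $(r^{-1/2}-Le^{-u/2})_+$, so $|c_r(u_1)-c_r(u)|\ll L\varphi e^{-u/2}$. This difference vanishes for $r>2e^u/L^2$. Since the $f_{\rm I}(r)$ with $r$ squarefree are orthonormal, the bound for $h''$ follows.
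\end{proof}

For $z\ge2$ let $h_z(u)=e^{-u/2}S_z(e^u)$, which is zero for $u<0$. Let $F_z(s)$ be $\prod_{p\le z}(1+X_pp^{-s})$ in model (I), and $\prod_{p\le z}(1-X_pp^{-s})^{-1}$ in model (II). For $s=\frac12+\kappa+it$ with $\kappa\ge0$, termwise integration and Taylor's formula give
\begin{align}
&\int_0^\infty h_z(u)e^{-(\kappa+it)u}\dd u=\frac{F_z(s)}s,\label{eq:mellin}\\
&|F_z(s)|^2\asymp\exp\Big(\sum_{p\le z}\frac{2X_p\cos(t\log p)}{p^{1/2+\kappa}}\mp\sum_{p\le z}\frac{\cos(2t\log p)}{p^{1+2\kappa}}\Big),\label{eq:euler}
\end{align}
with the upper sign in model (I).

\begin{lemma}\label{lem:avg}
Fix any $\eta>0$ and define $\B_L$ by~\eqref{eq:B}. For large $L$ and $1\le\tau\le L$,
$$
\E\left[\one_{\B_L}Q(L)\right]\ll L^{1+2\eta},\qquad
\E\Big[\one_{\B_L}\int_0^{2L}\Big(\frac1\tau\int_u^{u+\tau}h(w)\dd w\Big)^2\dd u\Big]\ll\frac{L^{1+2\eta}}\tau .
$$
\end{lemma}
\begin{proof}
Take $z=e^{3L}$, so that $h=h_z$ on $[0,3L]$. Averaging over intervals of length $\tau$ multiplies the Fourier transform by a factor of modulus at most $\min(1,2/(\tau|t|))$. By~\eqref{eq:mellin} and Plancherel's theorem, it is enough to prove that
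\begin{align}\label{eq:Fbound}
\E\left[\one_{\B_L}|F_z(1/2+it)|^2\right]\ll L^{1+2\eta}(1+|t|)^{1/2}.
\end{align}
In model (I) this is immediate, since $\E|F_z(1/2+it)|^2=\prod_{p\le z}(1+1/p)\ll L$.

In model (II), the squared modulus of the factor at $p$ has mean
\begin{align}\label{eq:factor}
\frac{1+1/p}{|1-p^{-1-2it}|^2}=\exp\left(\frac{1+2\cos(2t\log p)}p+O(p^{-2})\right).
\end{align}
The prime number theorem and partial summation give, for $2\le z_0\le z$, $t\ne0$ and some $c>0$,
\begin{align}\label{eq:cos}
\sum_{z_0<p\le z}\frac{\cos(2t\log p)}p\ll\frac1{|t|\log z_0}+(1+|t|)e^{-c\sqrt{\log z_0}} .
\end{align}
If $|t|\ge1$, use~\eqref{eq:cos} for the primes above $\exp(C\log^2(2+|t|))$, with $C$ large, and bound the cosine by $1$ for the others. This gives $\E|F_z(1/2+it)|^2\ll L\log^4(2+|t|)$.

If $|t|<1$, put $\log z_0=\min(L,1/|t|)$. The primes in $(z_0,z]$ contribute a factor with mean $O(L/\log z_0)$, by~\eqref{eq:factor} and~\eqref{eq:cos} (or by Mertens' estimate alone when $z_0=e^L$). By~\eqref{eq:euler}, on $\B_L$ the primes up to $z_0$ contribute
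$$
\ll L^{2\eta}(\log z_0)\exp\Big(\sum_{p\le z_0}\frac{2X_p(\cos(t\log p)-1)}{\sqrt p}\Big).
$$
The last exponential is independent of the larger primes, and its mean is at most $\exp\big(2t^2\sum_{p\le z_0}(\log p)^2/p\big)\ll1$. This proves~\eqref{eq:Fbound}.
\end{proof}

\section*{Appendix 2: Size of the conditional variance}
We compare the Euler product with critical Gaussian multiplicative chaos. Fix a smooth, even, positive definite function $\psi\ge0$, supported in $[-1,1]$ and non-increasing on $[0,1]$, with $\psi(0)=1$. Let $\Gamma_\ell(t)$ be the centred Gaussian field with independent increments in $\ell$ and
$$
\E\,\Gamma_\ell(t)\Gamma_\ell(t')=\int_1^{e^\ell}\psi(w(t-t'))\frac{\dd w}w .
$$
For $|t-t'|\le1$ this covariance equals $\min(\ell,\log(1/|t-t'|))+O(1)$. Put $M_\ell=\int_0^1\exp(\sqrt2\,\Gamma_\ell(t)-\ell)\dd t$. We need two published results.
\begin{itemize}
\item[(A)] (Duplantier, Rhodes, Sheffield and Vargas~\cite{DRSV1,DRSV2}.) As $\ell\to\infty$, $\sqrt\ell\,M_\ell$ converges in probability to an a.s.\ positive limit.
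\item[(B)] (Kahane~\cite{KAH}.) Let $\Gamma$ be a continuous centred Gaussian field on a compact interval, and let $\Psi$ be a bounded convex function on $[0,\infty)$. Then $\E\Psi\big(\int e^{\Gamma(t)-\E\Gamma(t)^2/2}\dd t\big)$ does not decrease if $\Gamma$ is replaced by such a field with pointwise larger covariance.
\end{itemize}

\begin{lemma}\label{lem:neg}
Let $H(\kappa)=\int_0^\infty h(u)^2e^{-2\kappa u}\dd u$. For all small $\kappa>0$,
$$
\E\,H(\kappa)^{-2}\ll\kappa^2\log(1/\kappa).
$$
\end{lemma}
\begin{proof}
Put $\ell=\log(1/\kappa)$. We first check that
\begin{align}\label{eq:gneg}
\E\,M_\ell^{-2}\ll\ell .
\end{align}
Such bounds are known (see~\cite{DRSV2}); we include the derivation from (A). Let $\lambda$ be large, $N=\lceil\lambda^2\rceil$ and $r=\log(2N)$. Suppose that $r\le\ell/2$. The field $\Gamma_\ell-\Gamma_r$ has the law of $\Gamma_{\ell-r}(e^r\,\cdot)$, and its restrictions to the intervals $[2ie^{-r},(2i+1)e^{-r}]$, $0\le i<N$, are independent. So $M_\ell$ is at least $\exp(\sqrt2\min_{[0,1]}\Gamma_r-2r)$ times the largest of $N$ independent copies of $M_{\ell-r}$. By (A), for some $c>0$ this largest copy is below $c/\sqrt\ell$ with probability at most $2^{-N}$. If instead $r>\ell/2$, we simply use $M_\ell\ge\exp(\sqrt2\min_{[0,1]}\Gamma_\ell-2r)$.

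For $r'\le2r$, the field $\Gamma_{r'}$ has variance $r'$ and is $O(e^{r'})$-Lipschitz as a map into $L^2$. Dudley's entropy bound gives $\E\max_{[0,1]}\Gamma_{r'}\ll r$, and Gaussian concentration gives $\P(\min_{[0,1]}\Gamma_{r'}<-\lambda)\le\exp(-c'\lambda^2/r)$. In both cases, uniformly in large $\ell$,
$$
\P\big(\sqrt\ell\,M_\ell<e^{-2\lambda}\big)\ll\exp(-c''\lambda^2/\log\lambda),
$$
which implies~\eqref{eq:gneg}.

Now let $z$ be so large that $\sum_{p>z}p^{-1-2\kappa}\le1$. For $|t|\le4$,
\begin{align}\label{eq:zeta}
\sum_{p\le z}\frac{\cos(t\log p)}{p^{1+2\kappa}}=\log|\zeta(1+2\kappa+it)|+O(1)=\min\Big(\ell,\log\frac1{|t|}\Big)+O(1).
\end{align}
For a real vector $\xi=(\xi_p)_{p\le z}$ put
$$
G(\xi)=\int_1^2\exp\Big(\sum_{p\le z}\frac{2\xi_p\cos(t\log p)}{p^{1/2+\kappa}}\Big)\dd t .
$$
By~\eqref{eq:mellin}, Plancherel's theorem, \eqref{eq:euler} and~\eqref{eq:zeta},
$$
H_z:=\int_0^\infty h_z(u)^2e^{-2\kappa u}\dd u\gg G\big((X_p)_{p\le z}\big).
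$$

Following Lindeberg, we replace the $X_p$ one at a time by independent standard normal variables. Fix all the coordinates except $\xi_p$, and write $\Phi(\xi_p)=G(\xi)^{-2}$. The $k$-th derivative of $G$ in $\xi_p$ is at most $(2/\sqrt p)^kG$ in modulus. Hence $|\Phi'''|\ll p^{-3/2}\Phi$ and $|\log(\Phi(w)/\Phi(0))|\le4|w|/\sqrt p$. For either law of $\xi_p$, Taylor's formula gives
$$
\E\Phi(\xi_p)=\Phi(0)+\tfrac12\Phi''(0)+O\big(p^{-3/2}\Phi(0)\big),\qquad\text{and}\qquad \E\Phi(\xi_p)\asymp\Phi(0).
$$
So the Rademacher expectation is at most $1+O(p^{-3/2})$ times the Gaussian one. The product of these factors over all $p$ converges.

When all the $\xi_p$ are Gaussian, the exponent in $G$ is a centred Gaussian field on $[1,2]$. By~\eqref{eq:zeta}, applied at $t-t'$ and $t+t'$, its covariance is within $O(1)$ of that of $\sqrt2\,\Gamma_\ell$; in particular, its variance is $2\ell+O(1)$. Compare it, using (B), with $\sqrt2\,\Gamma_\ell$ plus an independent normal variable of large constant variance. Taking $\Psi(w)=(w+\eps)^{-2}$ and letting $\eps\downarrow0$, we obtain from~\eqref{eq:gneg}
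$$
\E H_z^{-2}\ll e^{-2\ell}\,\E M_\ell^{-2}\ll\kappa^2\ell .
$$

Finally, $\E f(m)f(n)\ge0$, with equality unless $mn$ is a square. Therefore
\begin{align}\label{eq:crude}
\E(h(u)-h_z(u))^2\le\E h(u)^2\le\sum_{r\le e^u}\frac1r\le1+u .
\end{align}
Also $h_z(u)=h(u)$ when $z\ge e^u$. By dominated convergence, $H_z\to H(\kappa)$ in probability as $z\to\infty$, and Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
As in the lower bounds of~\cite{HAR}, we pass from $H$ to $Q$ by subtracting a tail:
$$
Q(T)\ge H(\kappa)-U,\qquad U=\int_T^\infty h(u)^2e^{-2\kappa u}\dd u .
$$

(a) Fix $\eps\in(0,1)$ and take $\kappa=(\log T)^2/T$. By Lemma~\ref{lem:neg}, $\P(H(\kappa)\le2T^{1-\eps})\ll T^{-2\eps}\log^5T$, and by~\eqref{eq:crude}, $\P(U\ge1)\ll1/T$. By Lemma~\ref{lem:avg} with $\eta=\eps$, we also have $\P(\B_T,\ Q(T)>T^{1+3\eps})\ll T^{-\eps}$. These bounds are summable along $T=2^j$. By the strong law, as in Step~1, a.s.\ $\B_T$ occurs for all large $T$. Since $Q$ is non-decreasing and $\eps$ is arbitrary, (a) follows.

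(b) Write $\bar Q=T/\sqrt{\log T}$. Lemma~\ref{lem:var} with $n=\lceil e^{20T}\rceil$ and $y=n^{9/10}$, combined with~\eqref{eq:harper} and~\eqref{eq:khin}, gives $\E Q(T)^{1/2}\ll\bar Q^{1/2}$ for all large $T$. Let $1/(2T)\le\delta\le1/2$, and put $W=2\log(1/\delta)$ and $\kappa=W/T$. Then
$$
\E U^{1/2}\le\sum_{j\ge1}e^{-jW}\,\E Q((j+1)T)^{1/2}\ll\delta^2\bar Q^{1/2}.
$$
By Lemma~\ref{lem:neg} and Markov's inequality,
$$
\P(Q(T)\le\delta\bar Q)\le\P(H(\kappa)\le2\delta\bar Q)+\P(U\ge\delta\bar Q)\ll(\delta W)^2+\delta^{3/2}\ll\delta .
$$
For $\delta<1/(2T)$ this probability is zero, because $Q(T)\ge Q(\log2)=1/2$. Integrating the tail bound gives $\E Q(T)^{-1/2}\ll\bar Q^{-1/2}$.
\end{proof}

\end{document}
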